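\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{re}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ff}{\mathfrak{f}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Soliton resolution for the Degasperis-Procesi equation]{Soliton resolution for entropy solutions of the Degasperis-Procesi equation with linear dispersion}
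\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Degasperis-Procesi equation with linear dispersion is a shallow-water model in which smooth solitons, dispersive radiation and shock waves coexist. We prove soliton resolution for every entropy solution with initial datum in $L^2(\R)$. As time tends to infinity, the solution splits into at most countably many separating smooth solitons and a remainder. The remainder tends to zero uniformly on the line, and in $L^2$ outside the cone of linear group velocities. No smallness, smoothness, weighted decay, sign or genericity condition is imposed, and the wave may break. The proof relies on a form of the Lax pair that holds across shocks up to a finite measure, and on a propagation estimate for densities built from its Weyl solutions.
\end{abstract}

\maketitle

\section{Introduction}

The Degasperis-Procesi (DP) equation
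\begin{equation}\label{DPm}
m_t+2ku_x+3mu_x+um_x=0,\qquad m\triangleq u-u_{xx},\quad x\in\R,\ t>0,
\end{equation}
was singled out in \cite{DP} by an integrability test. It has a third-order Lax pair \cite{DHH}, and it describes shallow-water waves of moderate amplitude \cite{CL}. Throughout this paper the dispersion coefficient $k$ is positive. In conservation form the equation reads
\begin{equation}\label{DP}
u_t+\big(\tfrac12u^2+P\big)_x=0,\qquad P\triangleq(1-\partial_x^2)^{-1}\big(\tfrac32u^2+2ku\big).
\end{equation}
Unlike solutions of the Korteweg-de Vries equation, DP waves can break \cite{LY}. Unlike solutions of the Camassa-Holm (CH) equation, they can then develop jumps \cite{CK,Lu}.

For each $c>2k$ there is a smooth solitary wave $\phi_c(x-ct)$, unique up to translation. Its profile is even, positive, exponentially decaying and strictly decreasing on $(0,\infty)$, and its height tends to $0$ as $c\to2k$ and to $\infty$ as $c\to\infty$; see \cite[Theorem 1.1 and Section 2]{LLW1}. Small waves obey the dispersion relation $\varpi(\xi)=2k\xi/(1+\xi^2)$, whose group velocities $\varpi'(\xi)$ fill the interval $[-k/4,2k]$. The \emph{soliton resolution conjecture} predicts that these two kinds of waves account for the long-time behavior of all solutions.

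Earlier work on this question is of two types. The first concerns solutions near a solitary wave. Li, Liu and Wu proved that $\phi_c$ is spectrally stable \cite{LLW1}. They then proved orbital stability for smooth data satisfying a sign condition on the momentum \cite{LLW2}; see also \cite{LP}. Deng, Johnson and Lafortune \cite{DJL} obtained linear asymptotic stability in weighted spaces. For the CH equation, nonlinear asymptotic stability of smooth solitons is established in \cite{CLLW}. For the DP peakons, which replace $\phi_c$ when $k=0$, we refer to \cite{LL,Mo}.

The second type uses inverse scattering \cite{CIL}. Boutet de Monvel and Shepelsky \cite{BS} and Zhou, Wang and Fan \cite{ZWF,WZF} derived long-time asymptotics from a Riemann-Hilbert problem. The closest result to ours is \cite{ZWF}, which gives soliton resolution for generic Schwartz data. This approach rests on a change of variable with Jacobian $(m+\frac23k)^{1/3}$. It requires $m+\frac23k>0$, and hence excludes wave breaking. For recent progress on soliton resolution without genericity in another integrable model, see \cite{GGM}.

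The goal of this paper is to prove the conjecture in the whole energy space, beyond wave breaking. The relevant energy, conserved by smooth solutions, is
\[
S(u)\triangleq\frac12\int_\R u\,(1-\partial_x^2)(4-\partial_x^2)^{-1}u\,dx,\qquad \tfrac18\|u\|_{L^2}^2\le S(u)\le\tfrac12\|u\|_{L^2}^2 .
\]
Following Coclite and Karlsen \cite{CK}, we select weak solutions by entropy inequalities. We call $u$ an \emph{entropy solution} of \eqref{DP} if
\begin{itemize}
\item $u:[0,\infty)\to L^2(\R)$ is bounded and weakly continuous, and $u\in L^\infty([t_1,t_2]\times\R)$ whenever $0<t_1<t_2<\infty$;
\item for every convex $\mathcal E\in C^2(\R)$, with $\mathcal G'(u)=u\mathcal E'(u)$, we have
\begin{equation}\label{entropy}
\mathcal E(u)_t+\mathcal G(u)_x+\mathcal E'(u)P_x\le0\quad\text{in }\mathcal D'((0,\infty)\times\R).
\end{equation}
\end{itemize}
The choices $\mathcal E(u)=\pm u$ give \eqref{DP}. Global strong solutions are entropy solutions. The following result is proved by standard means in Section \ref{s:2}.

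\begin{theorem}[existence]\label{existence}
For every $u_0\in L^2(\R)$ there is an entropy solution with $u(0)=u_0$.
\end{theorem}

There are several obstacles to describing these solutions for large time.
\begin{itemize}
\item Shocks dissipate $S$ and violate the Lax equation, so the flow is not isospectral.
\item The spectral problem is not self-adjoint. Its good properties depend on the sign of $m+\frac23k$, and here $m$ is a distribution of order two with no sign.
\item For $L^2$ data the classical scattering data are not defined. The radiation can carry a large energy, and one must show that it does not refocus at arbitrarily late times.
\end{itemize}
Our main result is the following.

\begin{theorem}[soliton resolution]\label{main}
Let $k>0$ and let $u$ be any entropy solution of \eqref{DP}. There exist $J_\infty\in\{0,1,2,\dots\}\cup\{\infty\}$, a nondecreasing integer-valued function $J(t)\to J_\infty$, and $J_\infty$ speeds $c_1\ge c_2\ge\dots>2k$ and $C^1$ curves $x_1,x_2,\dots$, with
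\[
\dot x_j(t)\to c_j,\qquad x_j(t)-x_{j+1}(t)\to\infty\qquad(t\to\infty),
\]
such that the remainder in
\[
u(t,x)=\sum_{j=1}^{J(t)}\phi_{c_j}(x-x_j(t))+u_{\rm rad}(t,x)
\]
has the following properties as $t\to\infty$.
\begin{enumerate}
\item $\|u_{\rm rad}(t)\|_{L^\infty(\R)}\to0$.
\item For every $\delta>0$, the $L^2$ norm of $u_{\rm rad}(t)$ on $\{x:\ x/t\notin[-\frac k4-\delta,\,2k+\delta]\}$ tends to $0$.
\item $S(u(t))-S(u_{\rm rad}(t))\to\sum_jS(\phi_{c_j})<\infty$.
\end{enumerate}
If $J_\infty=\infty$, then $c_j\to2k$.
\end{theorem}

\begin{re}
By (1), the largest jump of $u(t)$ tends to zero, and there are no breathers and no traveling shocks of finite energy. The theorem holds for each entropy solution, so no uniqueness theory is needed. In contrast with \cite{BS,ZWF}, we obtain no decay rate and no formula for the radiation. We do not claim that the speeds $c_j$ are distinct.
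\end{re}

\begin{re}
We classify all limits of $u(t_n+\cdot,x_n+\cdot)$ as $t_n\to\infty$, in the spirit of the compactness and rigidity method of Martel and Merle \cite{MM}. The idea that such limits should be reflectionless comes from the work of Kotani \cite{Ko} and Remling \cite{Re} on self-adjoint operators. Local conservation laws depending on a spectral parameter are central in the work of Killip and Vi\c san \cite{KV}, and our use of them is modeled on propagation estimates in linear scattering theory \cite{Gr}. The role of positivity in the DP spectral problem goes back to Lundmark and Szmigielski \cite{LS}. We use these ideas, but no theorem from these papers.
\end{re}

The paper proceeds as follows. In Section \ref{s:2} we prove Theorem \ref{existence}, write the Lax pair in a form that allows shocks, and show that all limit profiles satisfy $m+\frac23k\ge0$. In Section \ref{s:3} we study the spectral problem for such profiles and characterize the solitons. In Section \ref{s:4} we show that each part of the spectrum travels at its own speed, so that the limit profiles meet this characterization. Theorem \ref{main} is proved in Section \ref{s:5}.

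\section{Entropy Solutions and Their Limit Profiles}\label{s:2}

We use the notation
\[
\ka\triangleq\tfrac23k,\quad U\triangleq u+\ka,\quad M\triangleq U-U_{xx},\quad \cP\triangleq P+\tfrac32\ka^2,\quad v\triangleq(4-\partial_x^2)^{-1}u .
\]
Then
\begin{equation}\label{Pid}
P_{xx}=\cP-\tfrac32U^2,\qquad (4-\partial_x^2)\big(\tfrac13P-\ka v\big)=\tfrac12u^2+P .
\end{equation}

\subsection{Uniform bounds and dissipation}
If $u_x\le L$, then $|u(x)|\ge|u(x_0)|-L|x-x_0|$ on one side of any point $x_0$. Hence an $L^2$ function with $u_x$ bounded above tends to $0$ at infinity and satisfies the first of the bounds
\begin{equation}\label{interp}
\|u\|_{L^\infty}^3\le3\|u\|_{L^2}^2\sup u_x,\qquad \|P_{xx}\|_{L^\infty}\le C(1+\|u\|_{L^\infty}^2).
\end{equation}
The second is clear from the definition of $P$. Interpolation of this kind is used for related equations in \cite{MX}.

\begin{proof}[Proof of Theorem \ref{existence}]
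Add $\ep u_{xx}$ to the right side of \eqref{DP} and mollify $u_0$. Along the resulting smooth solution $S$ is nonincreasing. By the maximum principle and \eqref{interp}, $L(t)=\max u_x(t,\cdot)$ satisfies
\[
L'\le-L^2+\|P_{xx}\|_{L^\infty}\le-\tfrac12L^2+C .
\]
Thus the solution is global, and $u_x$ and $|u|^3$ are at most $C(1+1/t)$, uniformly in $\ep$. This gives local $BV$ bounds in $x$ and, by the equation, compactness in $L^1_{loc}((0,\infty)\times\R)$. Also $u_t$ is bounded in $L^\infty(0,\infty;H^{-2})$. Any limit as $\ep\to0$ is an entropy solution with datum $u_0$.
\end{proof}

From now on we fix an entropy solution. Its dissipation measure is
\[
\mu\triangleq-\big[(\tfrac12u^2)_t+(\tfrac13u^3)_x+uP_x\big]\ge0 .
\]
We define an energy density, whose integral is $S(u)$, and a flux by
\[
\fs(u)\triangleq\tfrac12u^2-6v^2-\tfrac32v_x^2,\qquad \ff(u)\triangleq\tfrac13u^3-v_xP_x+\ka\big(6v^2+\tfrac32v_x^2\big).
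\]
We write $L^1_{ul}$ for the space with norm $\sup_x\|\cdot\|_{L^1(x,x+1)}$.

\begin{lemma}\label{bounds}
For $t\ge1$ we have $|u|\le C$ and $u_x\le C$, and $t\mapsto u(t)$ is Lipschitz into $L^1_{ul}$. Moreover,
\begin{equation}\label{energy}
\fs_t+\ff_x=-\mu,\qquad \mu([1,\infty)\times\R)\le S(u(1)).
\end{equation}
For every $\mathcal E\in C^2$, convex or not, the left side of \eqref{entropy} is a measure on $\{t>1\}$ of modulus at most $C_{\mathcal E}\,\mu$.
\end{lemma}

\begin{proof}
Regard $u$ as a solution of Burgers' equation with the given source $-P_x$, which is Lipschitz in $x$. By Kruzhkov's uniqueness theorem \cite{Kr}, $u$ is the vanishing viscosity limit for that equation from almost any positive initial time. The maximum principle therefore gives Oleinik's estimate
\begin{equation}\label{oleinik}
u_x(t,\cdot)\le(t-t_0)^{-1}+\sup_{[t_0,t]}\|P_{xx}\|_{L^\infty}^{1/2},\qquad 0<t_0<t .
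\end{equation}
With $t_0=t-\frac12$ and \eqref{interp} we get $\sup_{[1,T]}\|u\|_{L^\infty}^3\le C(1+\sup_{[1/2,T]}\|u\|_{L^\infty})$, with $C$ independent of $T$. This bounds $|u|$ and then $u_x$. So the variation of $u(t)$ on unit intervals is bounded, and \eqref{DP} gives the Lipschitz continuity in time.

By \eqref{Pid}, $v_t=\ka v_x-\frac13P_x$. Together with $u=4v-v_{xx}$ this gives the identity in \eqref{energy}. The inequality follows by integration, since $\fs$ and $\ff$ are bounded in $L^1(\R)$. For the last claim, note that $Cu^2\pm\mathcal E(u)$ are convex on the range of $u$.
\end{proof}

\begin{lemma}\label{weights}
Let $\Theta>0$ be bounded with $|\Theta'|\le\nu\Theta$, where $\nu$ is small. For $u\in L^2\cap L^\infty$, the integral $\int\Theta\fs(u)$ is comparable to $\int\Theta u^2$, and with $\theta=C(\nu+\|u\|_{L^\infty})$,
\[
\big(-\tfrac k4-\theta\big)\int\Theta\fs(u)\le\int\Theta\ff(u)\le(2k+\theta)\int\Theta\fs(u).
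\]
\end{lemma}

\begin{proof}
For $\Theta=1$, the quadratic part of $\int\ff$ has the symbol $\varpi'(\xi)\frac{1+\xi^2}{2(4+\xi^2)}$, which is $\varpi'$ times the symbol of $S$. All convolution kernels in $\fs$ and $\ff$ are $O(e^{-|x|})$. Commuting $\sqrt\Theta$ with them costs $O(\nu)\int\Theta u^2$. The cubic terms are $O(\|u\|_{L^\infty})\int\Theta u^2$.
\end{proof}

A function $\tilde u$ on $\R^2$ is called a \emph{profile of speed} $\sigma\in[-\infty,\infty]$ if there are $t_n\to\infty$ and $x_n$ with $x_n/t_n\to\sigma$ such that
\[
u(t_n+\cdot,x_n+\cdot)\to\tilde u\quad\text{in }C_{loc}(\R;L^1_{loc}(\R)).
\]
By Lemma \ref{bounds}, every sequence $(t_n,x_n)$ with $t_n\to\infty$ has a subsequence that defines a profile.

\begin{lemma}\label{profiles}
Profiles solve \eqref{DP} on $\R^2$ and are uniformly bounded in $W^{1,\infty}(\R^2)$ and in $L^\infty(\R;L^2)$. At each time the convergence to a profile is locally uniform in $x$. The profiles with a speed in a given closed set form a translation invariant compact subset of $C_{loc}(\R^2)$.
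\end{lemma}

\begin{proof}
The equation and the bounds of Lemma \ref{bounds} pass to the limit. Since $\mu([T,\infty)\times\R)\to0$ as $T\to\infty$, a profile satisfies \eqref{entropy} with equality. Hence $\tilde u(-t,-x)$ satisfies \eqref{entropy} too, and \eqref{oleinik} gives $\tilde u_x\ge-C$. The functions $u(t_n+t,x_n+x)-Cx$ are monotone in $x$ and have a continuous limit, so they converge locally uniformly. The last claim follows from the Arzel\`a-Ascoli theorem and a diagonal argument.
\end{proof}

\subsection{The Lax pair in the presence of shocks}
The spectral problem of \cite{DHH} is
\begin{equation}\label{spec}
\psi_{xxx}-\psi_x=\zeta M\psi,\qquad\zeta\in\C .
\end{equation}
Put $V=\zeta U$ and $Y=(\psi,\ \psi_x+V\psi,\ \psi_{xx}+V_x\psi-V\psi_x-\frac12V^2\psi)^T$. For Lipschitz $u$, equation \eqref{spec} is equivalent to $Y_x=AY$, where
\[
A\triangleq\begin{pmatrix}-V&1&0\\-\frac32V^2&2V&1\\V^3&1-\frac32V^2&-V\end{pmatrix}.
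\]
This system contains no derivative of $u$, so it makes sense for all bounded $u$. With $E_{ij}$ the matrix units and $\zeta\ne0$, let $B\triangleq B_1+\cP B_2+P_xB_3$, where
\[
B_1=\ka A+\frac1\zeta\begin{pmatrix}\frac12V^2-1&0&1\\V^3&-V^2&0\\-\frac34V^4&V^3&\frac12V^2\end{pmatrix},\qquad B_2=-\zeta E_{31},\qquad B_3=\zeta(E_{32}-E_{21}).
\]
Direct computation gives
\begin{equation}\label{comm}
\partial_uB_1=-u\,\partial_uA,\quad [A,B_1]=-\tfrac32U^2B_3,\quad [A,B_2]=B_3,\quad [A,B_3]=B_2+\partial_uA .
\end{equation}
By \eqref{Pid} and \eqref{comm}, the curvature $\cF\triangleq A_t-B_x+[A,B]$ equals $A(u)_t-B_1(u)_x+\partial_uA(u)P_x$. Each entry has the form of the left side of \eqref{entropy}. Hence
\begin{equation}\label{curv}
|\cF|\le C_\zeta\,\mu\quad\text{for }t>1,\qquad\text{and}\qquad \cF=0\quad\text{for every profile}.
\end{equation}

For $u=0$ the matrices $A,B$ reduce to $A^0$ and $B^0=\ka(A^0)^{-1}$. The eigenvalues of $A^0$ are the roots of
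\[
r^3-r=\ka\zeta,\qquad \Re r_1\ge\Re r_2\ge\Re r_3 .
\]
Let $\la_*\triangleq-2/(3\sqrt3\,\ka)$. The identity $(r_1-r_2)^2=4-3r_3^2$ shows that $\Re r_1=\Re r_2$ exactly when $\zeta\in(-\infty,\la_*]$. Off this half-line, $r_1$ is analytic, $\Re r_1>0$, and $\Im r_1$ has the sign of $\Im\zeta$. Also $r_3(\zeta)=-r_1(-\zeta)$, and $r_1>1$ for $\zeta>0$.

We recall two standard facts on exponential dichotomies \cite{Co,Pa}. Let $A(x)$ be bounded with $A(x)\to A^0$ as $|x|\to\infty$, and let $\gamma\in\R$ differ from all $\Re r_i$. Let $\cY_\pm$ be the space of solutions of $Y_x=AY$ such that $e^{-\gamma x}Y$ is bounded near $\pm\infty$.
\begin{itemize}
\item[(D1)] The space $\cY_-(x)$ has the same dimension as the spectral subspace of $A^0$ for $\Re r>\gamma$, and lies within $O(\sup_{x'\le x}|A(x')-A^0|)$ of it. It depends continuously on parameters, and does not change as long as $\gamma$ crosses no $\Re r_i$. The analogous statements hold for $\cY_+$ and $\Re r<\gamma$.
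\item[(D2)] The operator $\partial_x-A+\gamma:W^{1,\infty}\to L^\infty$ is Fredholm of index zero. If it is injective, we say that there is a \emph{dichotomy at} $\gamma$. Its Green kernel is then $O(e^{-\nu|x-x'|})$, with constants depending only on $\|A-\gamma\|_{L^\infty}$ and the norm of the inverse. The dichotomy persists under perturbations that are small in $L^1_{ul}$. The projection $\Pi_A(x)$ onto $\cY_-(x)$ along $\cY_+(x)$ is bounded in $x$ and analytic in $A$. If $A$ and $\tilde A$ both have a dichotomy at $\gamma$, the resolvent identity gives
\begin{equation}\label{resolvent}
|\Pi_A-\Pi_{\tilde A}|\le C\,e^{-\nu|\cdot|}*|A-\tilde A| .
\end{equation}
\end{itemize}

\subsection{The sign of the momentum}
For smooth solutions with $k=0$, wave breaking is characterized by the sign pattern of the momentum; see \cite{Mc} for the CH equation and \cite{LYY} for the DP equation. We need a statement of this type for $k>0$ and for solutions that are only Lipschitz.

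\begin{theorem}\label{sign}
Every profile satisfies $M\ge0$ at all times.
\end{theorem}

\begin{proof}
In this proof $u$ denotes the profile. Fix $\zeta>|\la_*|$ and $\gamma\in(\Re r_2,r_1)$. Since $\cF=0$, there is a real solution $Y\ne0$ of $Y_x=AY$, $Y_t=BY$ on $\R^2$ with $Y(0,\cdot)\in\cY_-$. As $B$ is bounded, $Y(t,\cdot)\in\cY_-$ for all $t$. Let $\psi=Y_1$.

\smallskip
{\bf Step 1.} We claim that along every characteristic $\dot X=u(t,X)$,
\begin{equation}\label{growth}
\log|Y(t,X(t))|\le r_1X(t)+\ka t/r_1+o(|t|),\qquad t\to\pm\infty .
\end{equation}
Let $\Theta(x)=(1+e^{\nu x})^{-1}$ with $\nu$ small, and let $C_0>\|u\|_{L^\infty}$ be large. By $\fs_t+\ff_x=0$ and Lemma \ref{weights}, the integral $\int\Theta(x+R+C_0|t|)\fs\,dx$ is largest at $t=0$, where it tends to $0$ as $R\to\infty$. Since $u$ is Lipschitz, for each $\theta>0$ there is $R>|X(0)|$ such that $|u|+|P|+|P_x|\le\theta$ for $x\le-R-C_0|t|$.

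Measure $|Y|$ in an eigenbasis of $A^0$. By (D1), in this region the direction of $Y$ is within $O(\theta)$ of the first eigenvector. Integrating along the boundary $x=-R-C_0|t|$ gives $\log|Y|=r_1x+\ka t/r_1+O(\theta|t|)+O_\theta(1)$ there. From the boundary to $X(t)$ we use $\partial_x\log|Y|\le r_1+C|u|$ on an interval of length $O(R+|t|)$. Over that interval $\int|u|\,dx=O(\sqrt{R+|t|})$. Since $\theta$ is arbitrary, \eqref{growth} follows.

\smallskip
{\bf Step 2.} Let $D_t=\partial_t+u\partial_x$. The first two rows of $D_tY=(B+uA)Y$ give the first two of the identities
\[
D_t\psi=\zeta^{-1}(\psi_{xx}-\psi)+u_x\psi,\qquad D_t\psi_x=U\psi,\qquad D_t\psi_{xx}=U\psi_x+u_x(\psi-\psi_{xx}).
\]
For the third, integrate the second along the flow of $u$, which is bi-Lipschitz, and differentiate with respect to the starting point. All three hold along almost every characteristic. It follows that
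\begin{equation}\label{Qmono}
Q\triangleq2\psi\psi_{xx}-\psi_x^2-\psi^2\qquad\text{satisfies}\qquad D_tQ=2\zeta^{-1}(\psi_{xx}-\psi)^2\ge0 .
\end{equation}
Note that $|Q|\le C|Y|^2$. Where $\psi\ne0$, the function $a=\psi_x/\psi$ satisfies $Q/\psi^2=2a_x+a^2-1$. By (D1), $a\to r_1>1$ as $x\to-\infty$.

\smallskip
{\bf Step 3.} At $t=0$ we have $\int_x^{x+1}Q/\psi^2\to r_1^2-1>0$ as $x\to-\infty$. So $Q(0,\cdot)>0$ on sets of positive measure arbitrarily far to the left. Along almost every characteristic starting in such a set, $|Y|$ is bounded below for $t\ge0$ by \eqref{Qmono}. Then \eqref{growth} yields $\liminf_{t\to+\infty}X(t)/t\ge-\ka/r_1^2$. Characteristics do not cross, so this holds for all of them. Letting $\zeta\to\infty$ we obtain $X(t)\ge-o(t)$ as $t\to+\infty$.

The same argument applies to the solution $u(-t,-x)$, and shows that $X(t)\le o(|t|)$ as $t\to-\infty$. Now \eqref{growth} gives $Y(t,X(t))\to0$ as $t\to-\infty$. By \eqref{Qmono}, $Q\ge0$ almost everywhere.

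\smallskip
{\bf Step 4.} For almost every $t$, we thus have $2a_x\ge1-a^2$ on the maximal interval $(-\infty,x_0)$ where $\psi\ne0$. Hence $a>1$ and $|\psi|$ increases there, so $x_0=\infty$. By \eqref{spec}, $\zeta M=a_{xx}+\frac32(a^2)_x+a^3-a$. For real $\varrho\in C_c^\infty(\R)$, Young's inequality gives
\[
\zeta\langle M,\varrho^4\rangle=\int\Big(a(\varrho^4)''-\tfrac32a^2(\varrho^4)'+(a^3-a)\varrho^4\Big)dx\ge-C(\varrho).
\]
By continuity the lower bound holds for all $t$. Letting $\zeta\to\infty$ we get $\langle M,\varrho^4\rangle\ge0$. Taking mollifiers of the form $\varrho^4$ finishes the proof.
\end{proof}

\section{Spectral Analysis}\label{s:3}

In this section time is frozen, and $u\in L^2\cap W^{1,\infty}(\R)$ is any function with $M\ge0$. Then $M$ is a measure, and $u_x$ has a right-continuous version, which we use. Since $u_{xx}\le U$ and $u\to0$, also $u_x\to0$ at infinity. We call $(-\infty,\la_*)$ the \emph{band} and $(\la_*,0)$ the \emph{gap}.

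Let $\zeta\notin(-\infty,\la_*]$ and $\gamma\in(\Re r_2,\Re r_1)$. Let $\psi$ be a solution of \eqref{spec} spanning $\cY_-$. Let $\chi(x)$ be the corresponding solution for the potential $u(-\,\cdot)$, evaluated at $-x$. Thus $\chi'''-\chi'=-\zeta M\chi$, and $\chi$ decays at $+\infty$ at the rate $\Re r_1$. Put
\[
y=(\psi,\ \psi'-\psi,\ \psi''-\psi'),\qquad z=(\chi''-\chi',\ \chi-\chi',\ \chi).
\]
The vectors $y$ and $Y$ are related by a bounded unipotent matrix, and
\begin{equation}\label{ysys}
y_1'=y_1+y_2,\qquad y_2'=y_3,\qquad y_3'=-y_3+\zeta My_1 .
\end{equation}
The pairing
\[
[\psi,\chi]\triangleq z\cdot y=\psi''\chi-\psi'\chi'+\psi\chi''-\psi\chi
\]
is independent of $x$, and $\cY_+$ is the annihilator of $z$. We call $\zeta$ an \emph{eigenvalue} if $[\psi,\chi]=0$, that is, if there is no dichotomy at $\gamma$. Otherwise we normalize $[\psi,\chi]=1$ and set
\[
g(x,\zeta)\triangleq\psi\chi .
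\]
The products $y_iz_j$ are the entries of the dichotomy projection. They are bounded in $x$, analytic in $\zeta$, and conjugated when $\zeta$ is conjugated. Also $g(x,0)=\frac12$.

\begin{lemma}\label{cone}
Let $\zeta\neq0$, $\vartheta=\arg\zeta\in[0,\pi)$, and $\Gamma=\{0\}\cup\{w:0\le\arg w\le\vartheta\}$. Then $y_1,y_2,z_2,z_3$ never vanish, and
\[
\bar y_iy_j\in\Gamma,\qquad z_i\bar z_j\in\Gamma\qquad\text{for }i<j .
\]
Moreover, $\zeta$ is not an eigenvalue, and with an absolute constant $C$,
\begin{equation}\label{gbound}
|\psi\chi|+|\psi'\chi|+|\psi\chi'|\le C/\cos(\vartheta/2).
\end{equation}
\end{lemma}

\begin{proof}
Let $s=|\zeta|$. We first note that
\begin{equation}\label{rootineq}
2\Re r_1(\zeta)>r_1(s).
\end{equation}
Indeed, $\zeta\,\partial_\zeta r_1=\big(\frac1{r_1-1}+\frac1{r_1}+\frac1{r_1+1}\big)^{-1}$ has positive imaginary part for $0<\vartheta<\pi$. So $\Re r_1$ is strictly decreasing in $\vartheta$. At $\vartheta=\pi$ we have $2\Re r_1\ge r_1+r_2=-r_3=r_1(s)$.

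By \eqref{ysys}, the vector $p=(\bar y_1y_2,\bar y_1y_3,\bar y_2y_3)$ solves
\[
p_1'=p_1+p_2+|y_2|^2,\qquad p_2'=p_3+\zeta M|y_1|^2,\qquad p_3'=-p_3+\zeta M\bar p_1+|y_3|^2 .
\]
Regard the three squared moduli as forcing terms. The convex cone $\Gamma$ contains $1$ and $\zeta$, and is invariant under $w\mapsto\zeta\bar w$. Since $M\ge0$, the forcing takes values in $\Gamma^3$, and the forward propagator of the homogeneous system preserves $\Gamma^3$.

In the homogeneous system, the real and imaginary parts of $e^{-i\vartheta/2}p$ solve \eqref{ysys} with $\zeta$ replaced by $s$ and $-s$. So the propagator from $x'$ to $x>x'$ is $O_\theta(e^{(r_1(s)+\theta)(x-x')})$ for every $\theta>0$. By \eqref{rootineq}, the boundary term in Duhamel's formula vanishes as $x'\to-\infty$. Hence $p\in\Gamma^3$. Also $p_1\ne0$, because $\Gamma$ contains no line and $y_2/y_1\to r_1-1\ne0$ at $-\infty$. The vector $(z_3,z_2,z_1)(-x)$ solves \eqref{ysys} for the reflected potential, with the signs of the diagonal terms reversed. The same proof applies to it.

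Thus the arguments of the nonzero $y_i$ increase with $i$, and those of the nonzero $z_i$ decrease, in each case by at most $\vartheta$ in total. The three numbers $y_iz_i$ therefore lie in one sector of opening $\vartheta$, and
\[
|z\cdot y|\ge\cos(\vartheta/2)\sum_i|y_iz_i|>0 .
\]
Finally, the bounded functions $y_1z_2$, $y_2z_3$, $y_1z_3$ satisfy
\begin{gather*}
(\partial_x-1)(y_1z_2)=y_2z_2-y_1z_1,\qquad(\partial_x-1)(y_2z_3)=y_3z_3-y_2z_2,\\
(\partial_x-2)(y_1z_3)=y_2z_3-y_1z_2 .
\end{gather*}
Inverting $\partial_x-1$ and $\partial_x-2$ on $L^\infty$ gives \eqref{gbound}.
\end{proof}

We now attach a velocity to each $\la$ in the gap or the band. On the band we label the roots by continuity from $\Im\zeta>0$. Then $r_2=\bar r_1$ and $r_1-r_2=i\xi$, where $\xi=(3r_3^2-4)^{1/2}>0$ and $d\xi/d\la<0$. Define
\[
c(\la)\triangleq\frac{\ka}{r_1r_2}=\frac{r_3}{\la}=\frac{\ka}{r_3^2-1}\quad\text{on the gap},\qquad c(\la)\triangleq\varpi'(\xi)\quad\text{on the band}.
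\]
The function $c$ maps the gap bijectively onto $(2k,\infty)$. On the band it takes each value at most twice. Since $\ka/r_1-\ka/r_2=-i\varpi(\xi)$ near the band, in both cases
\begin{equation}\label{velocity}
c(\la)=-\lim_{\ep\downarrow0}\frac{\Re(\ka/r_1-\ka/r_2)}{\Re(r_1-r_2)}\Big|_{\zeta=\la+i\ep}.
\end{equation}
We say that $u$ is \emph{reflectionless} at a point $\la$ of the band if, for every $x$,
\begin{equation}\label{refl}
|z\cdot\bar y|=o(|z||y|)\qquad\text{for }\zeta=\la+i\ep,\ \ep\downarrow0 .
\end{equation}

\begin{theorem}\label{rigidity}
Suppose that $u$ is reflectionless at almost every point of the band.
\begin{enumerate}
\item If there is no eigenvalue in the gap, then $u=0$.
\item If $\la$ is the only eigenvalue in the gap, then $u$ is a translate of $\phi_{c(\la)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
A hat denotes evaluation at $-\zeta$. In the first two steps $x$ is fixed.

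\smallskip
{\bf Step 1.} We show that $g$ continues analytically across the band from above, and that
\begin{equation}\label{jump}
g+\bar g+\hat g=0\quad\text{on the band}.
\end{equation}
Let $a_-=\psi'/\psi$ and $a_+=-\chi'/\chi$. By Lemma \ref{cone}, $\Im a_\pm\ge0$ in the upper half-plane, so $a_\pm$ have finite boundary values almost everywhere. The functions $\hat a_\pm$, $\hat\psi''/\hat\psi$, $\hat\chi''/\hat\chi$ and $H\triangleq1/\hat g$ are analytic near the band and real on it, and $H>0$ there. Put
\[
w_1=a_-+\hat a_+,\qquad w_2=a_++\hat a_- .
\]
The constants $[\psi,\hat\psi]$ and $[\hat\chi,\chi]$ vanish, as one sees at $-\infty$ and $+\infty$ respectively. That is,
\[
\psi''/\psi=1+a_-\hat a_--\hat\psi''/\hat\psi,\qquad \chi''/\chi=1+a_+\hat a_+-\hat\chi''/\hat\chi .
\]
Substituting these in $z\cdot y$ gives $1/g=w_1w_2-H$. They also show that $y/\psi$ and $z/\chi$ have finite boundary values almost everywhere. Substituting them in \eqref{refl} gives
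\begin{equation}\label{w1w2}
\bar w_1w_2=H\quad\text{almost everywhere on the band}.
\end{equation}

Near a compact subinterval of the band, $\Im w_j\ge-C\Im\zeta$ above the axis and $\Im w_j\le C|\Im\zeta|$ below it. So $1/(w_1+i)$ is bounded above the axis, and $w_2/(H+iw_2)$ is bounded below it. By \eqref{w1w2} their boundary values agree almost everywhere, and by Morera's theorem they continue each other. Hence $w_1$ continues meromorphically across the band. So do $w_2$ and $g$.

Off a discrete subset of the band, \eqref{w1w2} now gives $g=\bar w_1/(2iH\Im w_1)$ with $\Im w_1>0$. This implies \eqref{jump}. It also implies that
\[
2iw_2g=\frac1{\Im w_1}\qquad\text{and}\qquad 2iw_1g=\frac{|w_1|^2}{H\Im w_1}
\]
are nonnegative on the band. By \eqref{gbound}, any pole of these two functions on the band is simple, and would force a change of sign. So they have no poles there. Their product is $4H|g|^2$, so $g$ has no poles there either.

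\smallskip
{\bf Step 2.} Put $g_1=g$, $g_3=\hat g$, $g_2=-g-\hat g$, and
\[
F_j(\zeta)=r_1^jg_1+r_2^jg_2+r_3^jg_3=(r_1^j-r_2^j)g+(r_3^j-r_2^j)\hat g,\qquad j=1,2 .
\]
Then $F_1$ is odd, $F_2$ is even, $F_2(0)=1$, and
\begin{equation}\label{vander}
g=g_0\,(F_2+r_1F_1),\qquad g_0\triangleq(3r_1^2-1)^{-1}.
\end{equation}
By \eqref{jump}, $F_j$ is real on the band. By Schwarz reflection and parity, $F_j$ is analytic on $\C$ except at $\pm\la_*$ and, in case (2), at $\pm\la$.

By \eqref{gbound}, $|F_j|\le C(1+|\zeta|)^{2/3}|\zeta|/|\Im\zeta|$. The sub-mean value inequality for $|F_j|^{1/2}$ then shows that the finite singularities are at most simple poles, and that $F_j=O(|\zeta|^{2/3})$ at infinity. So $F_j$ is rational and bounded at infinity. There is no pole at $\pm\la_*$, because $r_1-r_2=O(\ep^{1/2})$ at $\la_*+i\ep$, whence $F_j(\la_*+i\ep)=O(\ep^{-1/2})$.

In case (1) we conclude that $F_1=0$, $F_2=1$ and $g=g_0$. In case (2), write $c=c(\la)$. The function $F_1$ is a multiple of $\zeta/(\zeta^2-\la^2)$. The residue of $F_2$ at $\la$ equals that of $F_1$ times $r_1+r_2=-r_3=-c\la$. Hence $F_2=1-c\zeta F_1$. Since $g_0r_1=\frac12(1-\ka\zeta)+O(\zeta^2)$, formula \eqref{vander} gives, for some function $G$,
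\begin{equation}\label{taylor1}
g-g_0=G(x)\big(\zeta-(\ka+c)\zeta^2+O(\zeta^3)\big).
\end{equation}

\smallskip
{\bf Step 3.} We compute the same expansion from the differential equations. With $h=\psi'\chi-\psi\chi'$, the equations for $\psi,\chi$ and the normalization $[\psi,\chi]=1$ give
\[
h'''-h'=\zeta\big(2(Mg)'+Mg'\big),\qquad 4g(g''-g-1)=3(g')^2-3h^2 .
\]
By \eqref{resolvent}, $(g,h)\to(g_0,2r_1g_0)$ as $|x|\to\infty$, uniformly for small $\zeta$. These limits and the two equations determine the Taylor coefficients of $h$ and $g$ recursively. With $W=v+\ka/4$, so that $M=W''''-5W''+4W$, substitution confirms that
\begin{align*}
h&=1-\zeta U+\zeta^2\big(\cP+6W^2-6WW''+\tfrac92(W')^2\big)+O(\zeta^3),\\
g&=\tfrac12-3\zeta W+\zeta^2\cP+O(\zeta^3).
\end{align*}
Thus $g-g_0=-3v\zeta+P\zeta^2+O(\zeta^3)$. In case (1) we get $v=0$, so $u=0$.

In case (2), comparison with \eqref{taylor1} gives $P=3(\ka+c)v$. By \eqref{Pid} this is the traveling wave equation $\frac12u^2+P=cu$, where $c>2k$. It gives $P'=(c-u)u'$ and $P''=(c-2k)u-2u^2$, and hence
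\[
(c-u)^2(u')^2=(P')^2=u^2\big(u^2-2(c-\ka)u+c(c-2k)\big).
\]
The right side is negative at $u=c$. So $u<c$ everywhere, and $u$ is smooth. The zero potential has no eigenvalue, so $u\neq0$. The only nonzero orbit on this level curve that tends to the origin at both ends is that of $\phi_c$; see \cite[Section 2]{LLW1}.
\end{proof}

\section{Propagation of the Spectral Densities}\label{s:4}

We return to the entropy solution $u$. Spectral properties of a profile refer to its value at $t=0$. The goal of this section is the following result.

\begin{theorem}\label{transport}
Let $\la<0$, $\la\ne\la_*$, and consider a profile of speed $\sigma\ne c(\la)$.
\begin{enumerate}
\item If $\la$ is in the gap, then $\la$ is not an eigenvalue of the profile.
\item If $\la$ is in the band, then the profile is reflectionless at $\la$.
\end{enumerate}
\end{theorem}

We fix $\la$ and put $\zeta=\la+i\ep$, with $\ep>0$ small. Constants may depend on $u$ and $\la$. \emph{They are independent of $\ep$ unless they carry the subscript $\ep$.} We always let $t\to\infty$ first and $\ep\to0$ afterwards.

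\subsection{Weyl solutions at large times}
We use two dichotomies: the \emph{lower} one, for the parameter $\la$ and $\gamma\in(r_3,\Re r_2)$, and the \emph{upper} one, for the parameter $\zeta$ and $\gamma\in(\Re r_2,\Re r_1)$.

\begin{lemma}\label{dich}
There is $T_\ep>1$ such that both dichotomies hold for all $u(t)$ with $t\ge T_\ep$ and for all profiles, with constants independent of $t$ and of the profile. The constants of the lower dichotomy are also independent of $\ep$. The projections converge locally uniformly along any sequence that defines a profile, and along any convergent sequence of profiles.
\end{lemma}

\begin{proof}
Each profile has the upper dichotomy, by Theorem \ref{sign} and Lemma \ref{cone}. It has the lower one too, since the reflection $x\mapsto-x$ turns this into the upper dichotomy for the parameter $-\la>0$.

Suppose the inverses in (D2) fail to exist and be uniformly bounded for large $t$. Then there are $t_n\to\infty$ and $Y_n$ with $\|Y_n\|_{L^\infty}=1$ and $\|(\partial_x-A(t_n)+\gamma)Y_n\|_{L^\infty}\to0$. Choose $x_n$ with $|Y_n(x_n)|\ge\frac12$. A subsequence of $Y_n(x_n+\cdot)$ converges to a nonzero bounded element of the kernel for some profile, a contradiction. The same argument applies to a sequence of profiles. The convergence of the projections follows from \eqref{resolvent}.
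\end{proof}

From now on we write all vectors and matrices in the eigenbasis of $A^0$, normalized so that each eigenvector has first entry $1$. This basis depends analytically on the parameter near $\la$. In it, $A^0=\operatorname{diag}(r_i)$ and $B^0=\operatorname{diag}(\ka/r_i)$.

Let $\al$ span $\cY_-$ for the upper dichotomy, and let $\be$ span $\cY_+$ for the lower one. Thus $\al_x=A(\zeta)\al$ and $\be_x=A(\la)\be$. For a profile, the scalar solutions corresponding to $\al$ and $\be$ are $\psi(\cdot,\zeta)$ and $\chi(\cdot,-\la)$. The latter has no zero, by Lemma \ref{cone}. By compactness, the scalar solution $\be_1+\be_2+\be_3$ has no zero for $u(t)$ with $t$ large either. We normalize it to be positive.

For a small fixed $\nu>0$ put
\[
\eta\triangleq|u|+e^{-\nu|\cdot|}*|u|,\qquad f\triangleq|\al_2|/|\al| .
\]
Then $\eta$ is bounded in $L^2\cap L^\infty$. For $G\in\{A,B\}$, both $G-G^0$ and its derivative with respect to the parameter are $O(\eta)$. The lower dichotomy persists uniformly for parameters near $\la$, and $\al$ lies in its space $\cY_-$ for the parameter $\zeta$. Comparing both dichotomies with those of $A^0$ by \eqref{resolvent}, we get
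\begin{equation}\label{small}
|\al_3|\le C\eta|\al|,\qquad |\be_1|+|\be_2|\le C\eta|\be|,\qquad \|f\|_{L^2}\le C_\ep .
\end{equation}

Suppose now that $\la$ is in the band. For the parameter $\la$, complex conjugation takes the form $\al^*\triangleq(\bar\al_2,\bar\al_1,\bar\al_3)$ in our basis. It commutes with $A(\la)$ and $B(\la)$, and $\be^*=\be$. Define the real quantities
\[
N\triangleq\det(\al,\al^*,\be),\qquad n\triangleq|\al|^2|\be| .
\]
By \eqref{small} and the normalization, $\be_3=|\be|(1+O(\eta^2))$, and therefore
\begin{equation}\label{Nexp}
N=n\big(1-2f^2+O(\eta^2)\big).
\end{equation}

\begin{lemma}\label{Npos}
Let $\la$ be in the band. There is $K$, independent of $\ep$, such that $N\ge-(K-1)\ep n$ for all profiles and, after increasing $T_\ep$, for all $u(t)$ with $t\ge T_\ep$.
\end{lemma}

\begin{proof}
For a profile, write $y=\mathsf L(x,\zeta)\al$. The matrices $\mathsf L^{\pm1}$ are uniformly bounded and Lipschitz in the parameter. Moreover, $\overline{\mathsf L(x,\la)\al}=\mathsf L(x,\la)\al^*$, and $\det\mathsf L(x,\la)$ is the Vandermonde determinant $-i\xi|r_1-r_3|^2$. We have $\mathsf L(x,\la)\be=(\hat z_3,-\hat z_2,\hat z_1)$, where $\hat z=z(x,-\la)$ has nonnegative entries by Lemma \ref{cone}. Hence, by that lemma again,
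\begin{align*}
\xi|r_1-r_3|^2N+O(\ep n)&=i\det\big(y,\bar y,\mathsf L(x,\la)\be\big)\\
&=2\Im\big(\hat z_1\bar y_1y_2+\hat z_2\bar y_1y_3+\hat z_3\bar y_2y_3\big)\ge0 .
\end{align*}
So $N/n\ge-C\ep$ for all profiles. For fixed $\ep$, compactness and Lemma \ref{dich} give $N/n\ge-(C+1)\ep$ for $u(t)$, for all $x$ and all large $t$.
\end{proof}

\subsection{A balance law}
We define
\[
\begin{aligned}
&\cN\triangleq|\al|^{-2},&&q\triangleq1&&\text{if $\la$ is in the gap},\\
&\cN\triangleq N+K\ep n,&&q\triangleq\ep n/\cN&&\text{if $\la$ is in the band},
\end{aligned}
\]
and in both cases
\[
e\triangleq qf^2,\qquad b\triangleq q\eta^2 .
\]
We have $0<q\le1$, so $\int b\,dx\le C$. In the band, $\cN\le Cn$ and \eqref{Nexp} give
\begin{equation}\label{qbound}
C^{-1}\ep\le q\le C(\ep+e+b).
\end{equation}
The next lemma says that $e$ is, up to errors of size $b$, a conserved density that moves with velocity $c(\la)$.

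\begin{lemma}\label{balance}
For $t\ge T_\ep$ there are real functions $\rho,j$, bounded in $L^1(\R)$ for fixed $\ep$, such that
\begin{equation}\label{rhoj}
\rho=d_\ep e+O(\sqrt{eb}+b),\qquad j=c_\ep d_\ep e+O(\sqrt{eb}+b).
\end{equation}
Here $d_\ep\to d>0$ and $c_\ep\to c(\la)$ as $\ep\to0$. For $T_\ep<t_1<t_2$ and any smooth $\Phi(t,x)$,
\begin{equation}\label{law}
\Big|\Big[\int\Phi\rho\,dx\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int(\Phi_t\rho+\Phi_xj)\,dx\,dt\Big|\le C_\ep\|\Phi\|_{W^{1,\infty}}\,\mu([t_1,\infty)\times\R).
\end{equation}
\end{lemma}

\begin{proof}
For $G\in\{A,B\}$, let $\cD_G$ denote the derivative of a function of $(\al,\be)$ in the direction $(G(\zeta)\al,G(\la)\be)$. Then $\cD_G\log\cN$ does not depend on the normalization of $\al$ and $\be$, and $\cD_A\log\cN=\partial_x\log\cN$. Put $d_G=\Re(G^0_{11}-G^0_{22})(\zeta)$.

\smallskip
{\bf Step 1.} We compute $\cD_G\log\cN$ at a point where $|\al|=|\be|=1$. By \eqref{small},
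\begin{equation}\label{Dnorm}
\cD_G\log|\al|^2=2\Re G_{11}(\zeta)-2d_Gf^2+O(\eta f+\eta^2),\qquad \cD_G\log|\be|=G_{33}(\la)+O(\eta^2).
\end{equation}
In the gap, with $\ell_G\triangleq-2\Re G_{11}(\zeta)$, this reads
\begin{equation}\label{Dgap}
\cD_G\log\cN=\ell_G+2d_Ge+O(\sqrt{eb}+b).
\end{equation}

In the band, let $\Delta=G(\zeta)-G(\la)$. Then $\Delta=\Delta^0+O(\ep\eta)$, where $\Delta^0$ is diagonal and $O(\ep)$. Since $G_{22}(\la)=\overline{G_{11}(\la)}$, we have $d_G=\Re(\Delta^0_{11}-\Delta^0_{22})$ and
\[
\ell_G\triangleq2\Re G_{11}(\zeta)+G_{33}(\la)=\tr G(\la)+2\Re\Delta_{11}.
\]
Multilinearity of the determinant gives
\[
\cD_GN-\ell_GN=2\Re\det\big((\Delta-\Delta_{11}I)\al,\al^*,\be\big).
\]
The three entries of $(\Delta-\Delta_{11}I)\al$ are
\[
O(\ep\eta(f+\eta)),\qquad(\Delta^0_{22}-\Delta^0_{11})\al_2+O(\ep\eta),\qquad O(\ep\eta).
\]
Expanding along the column $\be$ and using \eqref{small}, we obtain
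\[
\cD_GN-\ell_GN=2d_Gf^2+O(\ep(\eta f+\eta^2)).
\]
By \eqref{Dnorm}, $\cD_Gn-\ell_Gn=-2d_Gf^2+O(\eta f+\eta^2)$. Adding $K\ep$ times this identity and dividing by $\cN$ gives
\begin{equation}\label{Dband}
\cD_G\log\cN=\ell_G+2(1-K\ep)\ep^{-1}d_G\,e+O(\sqrt{eb}+b).
\end{equation}

\smallskip
{\bf Step 2.} We remove the constant and linear parts of $\ell_G$. A commutator with the diagonal matrix $A^0$ has zero diagonal. So \eqref{comm} at $u=0$ gives $(B_3)_{ii}=0$, $(B_2)_{ii}=-\partial_uA_{ii}|_{u=0}$ and $\partial_uB_1|_{u=0}=0$. Hence there are real constants $\ell_A^0,\ell_B^0,\tau$ such that
\[
\ell_A=\ell_A^0+\tau u+O(u^2),\qquad \ell_B=\ell_B^0-\tau\big(\tfrac12u^2+P\big)+O(u^2).
\]
In the band, $\tr G(\la)$ is constant, so $\tau=O(\ep)$ and the remainders are $O(\ep u^2)$. In both cases the remainders are $O(b)$, by \eqref{qbound}. Define
\begin{equation}\label{defrho}
\rho\triangleq\cD_A\log\cN-\ell_A^0-\tau u,\qquad j\triangleq-\cD_B\log\cN+\ell_B^0-\tau\big(\tfrac12u^2+P\big).
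\end{equation}
As $\ep\to0$, $d_A$ has a positive limit in the gap, and $d_A/\ep\to-d\xi/d\la>0$ in the band. So \eqref{rhoj} follows from \eqref{Dgap}, \eqref{Dband} and \eqref{velocity}, with $c_\ep=-d_B/d_A$. The $L^1$ bounds follow from \eqref{small}.

\smallskip
{\bf Step 3.} We prove \eqref{law}. In this step constants and decay rates may depend on $\ep$. Replace $A$ and $B$ by their mollifications in $(t,x)$. By Lemma \ref{bounds} the change in $A$ tends to zero in $L^1_{ul}$, uniformly in $t$. So the dichotomies persist with uniform constants, and the projections converge uniformly. In particular $\cN\ge\ep n/2$ in the band. The new curvature $\tilde\cF$ is the mollification of $\cF$ plus a bounded term that tends to zero in $L^1_{loc}$.

The new upper projection $\Pi$ is $C^1$ with bounded derivatives, and locally in $t$ we can choose $\al$ of class $C^1$. The vector $\mathsf r=\al_t-B\al$ solves $\mathsf r_x=A\mathsf r+\tilde\cF\al$. Write $\mathsf r=\theta\al+\mathsf r^\perp$ with $\Pi\mathsf r^\perp=0$. Then $\theta_x\al=\Pi\tilde\cF\al$. Also $\mathsf r^\perp=(I-\Pi)(\Pi_t-B)\al$ is bounded by a multiple of $|\al|$, so it is given by Duhamel's formula from $-\infty$. Therefore
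\[
|\theta_x|\le C|\tilde\cF|,\qquad|\mathsf r^\perp|\le C|\al|\,\big(e^{-\nu|\cdot|}*|\tilde\cF|\big).
\]
The same holds for $\be$, with a real coefficient $\theta'$ in place of $\theta$, on integrating from $+\infty$. Let $|\tilde\cF|$ now stand for the sum over the two parameters $\zeta$ and $\la$. By the homogeneity of $\cN$,
\[
\partial_t\log\cN=\cD_B\log\cN+\theta_1+\theta_2,\qquad|\partial_x\theta_1|\le C|\tilde\cF|,\quad|\theta_2|\le Ce^{-\nu|\cdot|}*|\tilde\cF| ,
\]
where $\theta_1=-2\Re\theta$ in the gap and $\theta_1=2\Re\theta+\theta'$ in the band. Differentiating in $x$, we get
\[
\partial_t(\cD_A\log\cN)-\partial_x(\cD_B\log\cN)=\partial_x\theta_1+\partial_x\theta_2 .
\]
Now remove the mollification and use \eqref{curv} and \eqref{DP}. We find $\rho_t+j_x=\mu_1+\partial_x\mu_2$, where the measures $\mu_1,\mu_2$ have mass at most $C\mu([t_1,\infty)\times\R)$ on $\{t>t_1\}$. Since $\rho$ is continuous in $t$ with values in $L^1_{loc}$, and $\rho,j$ are bounded in $L^1$, this gives \eqref{law}.
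\end{proof}

Steps 1 and 2 are pointwise in $(t,x)$, so \eqref{rhoj} and \eqref{defrho} apply to profiles as well.

\subsection{The propagation estimate}
For $\delta>0$, let $\cK_\delta$ be the compact set of profiles having a speed $\sigma$ with $|\sigma-c(\la)|\ge\delta$. Let $q_\delta(\ep)\le1$ be the supremum of $q$ over all points and all profiles in $\cK_\delta$.

\begin{lemma}\label{propagation}
For every $\delta>0$ there is $C_\delta$ such that, for all small $\ep$,
\begin{equation}\label{prop1}
\limsup_{T\to\infty}\int_{|x/T-c(\la)|\ge2\delta}e(T,x)\,dx\le C_\delta\,q_\delta(\ep).
\end{equation}
Consequently, every profile in $\cK_{3\delta}$ satisfies
\begin{equation}\label{prop2}
\int_\R(e+b)\,dx\le C_\delta\,q_\delta(\ep).
\end{equation}
\end{lemma}

\begin{proof}
Let $c'=c(\la)+\delta$. By compactness and Lemma \ref{dich},
\begin{equation}\label{bsmall}
\limsup_{t\to\infty}\int_{x\ge c't}b\,dx\le C\limsup_{t\to\infty}\sup_{x\ge c't}q\le Cq_\delta(\ep).
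\end{equation}
For small $\ep$ we have $c_\ep<c'-\delta/2$. Then \eqref{rhoj} and Young's inequality give
\[
j-c'\rho\le C_\delta b,\qquad e\le C(\rho+Cb).
\]
Let $\Phi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\delta,\infty)$. Apply \eqref{law} on $[t_1,T]$ with $\Phi=\Phi_0((x-c't)/T)$:
\[
\int\Phi\rho\,dx\Big|_{t=T}\le\int\Phi\rho\,dx\Big|_{t=t_1}+\frac{C_\delta}T\int_{t_1}^T\!\!\int_{x\ge c't}b\,dx\,dt+C_{\ep,\delta}\,\mu([t_1,\infty)\times\R).
\]
As $T\to\infty$, the first term on the right tends to $0$ by dominated convergence. We use \eqref{bsmall} and then let $t_1\to\infty$. This proves \eqref{prop1} for the half-line $x\ge(c(\la)+2\delta)T$. The other half-line is symmetric. Passing to the limit on bounded intervals around $x_n$ gives \eqref{prop2}.
\end{proof}

We use this estimate twice. The trivial bound $q_\delta\le1$ first excludes bound states. This forces $q_\delta(\ep)\to0$, and the estimate then excludes reflection.

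\begin{proof}[Proof of Theorem \ref{transport}]
By \eqref{prop2}, for every $\delta>0$,
\begin{equation}\label{first}
\int(e+b)\,dx\le C\quad\text{on }\cK_\delta,\ \text{uniformly for small }\ep .
\end{equation}
Constants may now depend on $\delta$.

Let $\la$ be in the gap. By (D1), the direction of $\al$ converges as $\ep\to0$ to that of the corresponding solution for the parameter $\la$. By Fatou's lemma, $f\in L^2$ for that solution. If $\la$ were an eigenvalue, then (D1) and \eqref{small} would give $f\to1$ as $x\to+\infty$. This proves (1). From now on $\la$ is in the band.

\smallskip
{\bf Step 1.} We claim that on $\cK_\delta$,
\begin{equation}\label{weyl}
\ep\int_{-\infty}^xn\,dx'\le C\cN(x).
\end{equation}
We have $\ell_A^0=2\Re(r_1(\zeta)-r_1(\la))=d_A+O(\ep^2)\ge C^{-1}\ep$. Also $\tau=O(\ep)$ and $\rho\ge-Cb$. By \eqref{defrho} and Young's inequality, $\partial_x\log\cN\ge\ep/C-Cb$. So $\cN(x')\le Ce^{-\ep(x-x')/C}\cN(x)$ for $x'<x$. Since $\ep n=q\cN$, the claim follows from \eqref{qbound} and \eqref{first}.

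\smallskip
{\bf Step 2.} We show that $q_\delta(\ep)\to0$ as $\ep\to0$. Otherwise there are $\ep_i\to0$ and profiles in $\cK_\delta$ with $q(0,0)\ge C^{-1}$. We may assume that they converge to some $\tilde u\in\cK_\delta$. Normalize $|\al(0)|=|\be(0)|=1$. Then $\cN(0)\le C\ep_i$, and \eqref{weyl} gives $\int_{-\infty}^0n\le C$. In the limit we obtain, for the profile $\tilde u$, a solution $\al^0\ne0$ of $\al^0_x=A(\la)\al^0$ such that
\[
n^0\triangleq|\al^0|^2|\be|\in L^1(-\infty,0).
\]
It lies in the space $\cY_-$ of the lower dichotomy, so its angle with $\be$ is bounded below. Replacing $\al^0$ by $\al^0+(\al^0)^*$ or $i(\al^0-(\al^0)^*)$, we may assume $(\al^0)^*=\al^0$. Let $I(x)=\int_{-\infty}^xn^0$. Since $\partial_x\log n^0$ is bounded, $n^0\le CI$.

Now let $\al$ be the Weyl solution of $\tilde u$ for an arbitrary small $\ep$, and put $\omega=\det(\al,\al^0,\be)$. Then $|\omega|\le\sqrt{nn^0}$, which is integrable at $-\infty$. Since $\tr A=0$, we have $|\omega_x|\le C\ep\sqrt{nn^0}$. By the Cauchy-Schwarz inequality and \eqref{weyl},
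\[
|\omega|\le C(\ep\cN I)^{1/2}.
\]
The complex plane spanned by $\al^0$ and $\be$ is invariant under $*$, so the form $N$ vanishes on it. The distance from $\al$ to this plane is at most $C|\omega|/(|\al^0||\be|)$. Hence $|N|\le C|\omega|(n/n^0)^{1/2}$. Dividing $\cN=N+K\ep n$ by $\cN$, we get
\[
1\le C(qI/n^0)^{1/2}+Kq .
\]
Since $n^0\le CI$, it follows that $\partial_x\log I=n^0/I\le Cq$. By \eqref{qbound} and \eqref{first},
\[
\log\frac{I(0)}{I(-L)}\le C(\ep L+1)\qquad\text{for all }L>0 .
\]
Let $\ep\to0$ and then $L\to\infty$. Since $I(-L)\to0$, this is a contradiction.

\smallskip
{\bf Step 3.} Fix a profile of speed $\sigma\ne c(\la)$. By Step 2 and \eqref{prop2},
\begin{equation}\label{second}
\sup_xq+\int(e+b)\,dx\to0\qquad\text{as }\ep\to0 .
\end{equation}
Write the upper projection as $\al Z$. The row vector $Z$ satisfies $Z\al=1$ and $Z_x=-ZA(\zeta)$. Put $D=Z\al^*$, which is bounded in $x$ for each $\ep$.

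The vector $Z$ annihilates the space $\cY_+$ of the lower dichotomy for the parameter $\zeta$. So $|Z\be|\le C\ep|Z||\be|$ by \eqref{resolvent}. For small $\ep$ we have $N=(1-Kq)\cN\ge\cN/2$. Cramer's rule in the basis $\al,\al^*,\be$ gives $\ep|Z||\al|\le Cq(1+|D|+\ep|Z||\al|)$. By \eqref{second} the last term can be absorbed, and
\[
\ep|Z||\al|\le Cq(1+|D|).
\]
With $\Delta=A(\zeta)-A(\la)$ we have
\[
D_x=Z\big((\Delta\al)^*-\Delta\al^*\big)=\big(\overline{\Delta^0_{11}}-\Delta^0_{22}\big)D+O\big(\ep|Z||\al|(f+\eta)\big).
\]
The coefficient of $D$ has real part $d_A\ge C^{-1}\ep$. By \eqref{qbound},
\[
q(f+\eta)\le C\sqrt{q(e+b)}\le C\big(\sqrt{\ep(e+b)}+e+b\big).
\]
Integrating from $+\infty$ and using the Cauchy-Schwarz inequality, we obtain
\[
\sup|D|\le C(1+\sup|D|)\Big[\Big(\int(e+b)\,dx\Big)^{1/2}+\int(e+b)\,dx\Big].
\]
So $\sup|D|\to0$ by \eqref{second}. Finally, with $\mathsf L$ as in Lemma \ref{Npos}, we have $y=\mathsf L\al$ and $z=Z\mathsf L^{-1}$. Hence $z\cdot\bar y=D+O(\ep|z||y|)$. Since $|z||y|\ge|z\cdot y|=1$, this proves \eqref{refl}.
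\end{proof}

\section{Soliton Resolution of the DP Entropy Solutions}\label{s:5}

In this section we prove Theorem \ref{main}. We first classify the profiles, and then show that their speeds cannot drift.

\begin{lemma}\label{classify}
Suppose that a profile of speed $\sigma$ is nonzero at $t=0$. Then $2k<\sigma<\infty$, and at $t=0$ the profile is a translate of $\phi_\sigma$. The point $\la$ of the gap with $c(\la)=\sigma$ is an eigenvalue of it.
\end{lemma}

\begin{proof}
By Theorem \ref{transport}, the profile is reflectionless at all but at most two points of the band. Its only possible eigenvalue in the gap is the solution of $c(\la)=\sigma$. Now apply Theorems \ref{sign} and \ref{rigidity}.
\end{proof}

Let $\Sigma\subset(2k,\infty)$ be the set of speeds of nonzero profiles. It is bounded, because $u$ is bounded for $t\ge1$.

\begin{lemma}\label{discrete}
The set $\Sigma$ has no accumulation point other than possibly $2k$.
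\end{lemma}

\begin{proof}
We claim that each $\sigma\in\Sigma$ is the speed of a nonzero profile along a subsequence of \emph{any} given sequence $t_n\to\infty$. Suppose not. Then there is $\delta>0$ such that all profiles along subsequences of $(t_n)$ with speed in $[\sigma-2\delta,\sigma+2\delta]$ vanish at $t=0$. Indeed, otherwise Lemma \ref{classify} and a diagonal argument would produce $\phi_\sigma$.

Take $\la$ in the gap with $c(\la)=\sigma$, and use the notation of Section \ref{s:4}. Let $\varsigma=(|\al_2|^2+|\al_3|^2)/|\al_1|^2$. For fixed $\ep$ and large $n$, Lemma \ref{dich} gives $\varsigma(t_n,x)\le1$ on the interval $|x/t_n-\sigma|\le2\delta$. There the equation for $\al$ gives $\varsigma_x\le-C^{-1}\varsigma+Cu^2$. Since $e\le\varsigma$, the integral of $e(t_n)$ over this interval is at most $C$. Together with \eqref{prop1}, this gives $\limsup_n\int_\R e(t_n)\,dx\le C$, uniformly in $\ep$.

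By \eqref{law} with $\Phi=1$, the integral $\int\rho\,dx$ converges as $t\to\infty$. By \eqref{rhoj},
\[
C^{-1}\int e\,dx-C\le\int\rho\,dx\le C\int e\,dx+C .
\]
So $\limsup_{t\to\infty}\int e(t)\,dx\le C$, and every profile has $\int e\,dx\le C$, uniformly in $\ep$. As in the proof of Theorem \ref{transport}(1), $\la$ is then not an eigenvalue of any profile. This contradicts Lemma \ref{classify} and proves the claim.

Given distinct $\sigma_1,\dots,\sigma_p\in\Sigma$, we can thus realize all $\phi_{\sigma_i}$ along one sequence of times. Their centers separate, so $\sum_i\|\phi_{\sigma_i}\|_{L^2}^2\le\sup_t\|u(t)\|_{L^2}^2$. Since $\|\phi_c\|_{L^2}$ is bounded below on compact subsets of $(2k,\infty)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1.} We construct the curves. Let $u^\sharp$ and $\phi_c^\sharp$ be the convolutions of $u$ and $\phi_c$ in $x$ with the standard Gaussian density. Since $\phi_c$ is even and strictly decreasing on $(0,\infty)$, the only critical point of $\phi_c^\sharp$ is a nondegenerate maximum at $0$. By Lemma \ref{discrete}, for each $l>0$ only finitely many $c\in\Sigma$ have $\phi_c^\sharp(0)\ge l$. Fix $l>0$ different from all values $\phi_c^\sharp(0)$, $c\in\Sigma$, and let
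\[
\mathcal C_l=\{(t,x):\ u^\sharp_x(t,x)=0,\ u^\sharp(t,x)\ge l\}.
\]
By Lemma \ref{classify}, any profile along points of $\mathcal C_l$ equals, at $t=0$, one of these finitely many $\phi_c$. Hence there is $T$ such that $u^\sharp>l$ and $u^\sharp_{xx}\le-C^{-1}$ on $\mathcal C_l\cap\{t\ge T\}$.

The function $u^\sharp_x$ is $C^1$ with bounded derivatives, and $u^\sharp(T,x)\to0$ as $|x|\to\infty$. By the implicit function theorem, $\mathcal C_l\cap\{t\ge T\}$ is a finite disjoint union of $C^1$ graphs $x=x_j(t)$ over $[T,\infty)$. The path $t\mapsto u(t,x_j(t)+\cdot)$ is continuous and precompact in $L^1_{loc}$, and has finitely many limit points. So it converges. That is, for some $c_j\in\Sigma$,
\begin{equation}\label{local}
u(t,x_j(t)+\cdot)\to\phi_{c_j}\quad\text{locally uniformly}.
\end{equation}
By \eqref{DP} and the traveling wave equation, $\dot x_j=-u^\sharp_{xt}/u^\sharp_{xx}\to c_j$. The distance between two different curves tends to infinity, because $\phi^\sharp_{c_j}$ has only one critical point and it is nondegenerate.

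As $l\downarrow0$ the families of curves increase, if we identify curves that agree for large $t$. For each $c>2k$, only finitely many curves in their union have speed at least $c$. So we can label the curves by their eventual order, $x_1>x_2>\cdots$. Then $c_1\ge c_2\ge\cdots$, and $c_j\to2k$ if their number $J_\infty$ is infinite.

\smallskip
{\bf Step 2.} For finite $J\le J_\infty$ put $R_J(t)=u(t)-\sum_{j\le J}\phi_{c_j}(\cdot-x_j(t))$. If $J=J_\infty$, we set $c_{J+1}=2k$ and $\phi_{2k}=0$. We claim that
\begin{equation}\label{sup}
\limsup_{t\to\infty}\|R_J(t)\|_{L^\infty}\le\sup_{2k\le c\le c_{J+1}}\|\phi_c\|_{L^\infty}.
\end{equation}
Take $t_n\to\infty$ and points $p_n$, and pass to a subsequence that defines a profile. If $p_n-x_j(t_n)$ is bounded along a subsequence for some $j\le J$, then $R_J(t_n,p_n)\to0$ along it by \eqref{local}. Otherwise $R_J(t_n,p_n)$ tends to the value of the profile at the origin. If the profile is nonzero at $t=0$, it is a translate of some $\phi_c$ with $c\in\Sigma$. Then $u^\sharp(t_n)$ has a local maximum of height close to $\phi_c^\sharp(0)$ at a bounded distance from $p_n$. Along a subsequence this maximum lies on one curve $x_j$. Necessarily $j>J$ and $c=c_j$, which proves \eqref{sup}.

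By \eqref{local}, $R_J(t,x_j(t)+\cdot)\to0$ locally uniformly for each $j\le J$. The solitons and all convolution kernels decay exponentially. Therefore
\begin{equation}\label{decouple}
\fs(u)-\fs(R_J)-\sum_{j\le J}\fs(\phi_{c_j})(\cdot-x_j)\to0\quad\text{in }L^1(\R),
\end{equation}
and the same holds for $\ff$. Also $\ff(\phi_c)=c\,\fs(\phi_c)$, by \eqref{energy} for the traveling wave.

\smallskip
{\bf Step 3.} Let $\delta>0$ and $c_{J+1}<2k+\delta$. We claim that
\begin{equation}\label{ext}
\int_{x\ge(2k+\delta)T}R_J(T)^2\,dx+\int_{x\le-(k/4+\delta)T}R_J(T)^2\,dx\to0\qquad(T\to\infty).
\end{equation}
Each soliton with $j>J$ contributes $o(1)$ to these integrals. So we may increase $J$, and by \eqref{sup} assume that $\|R_J(t)\|_{L^\infty}$ is as small as we wish for large $t$. Let $c'=2k+\delta/2$, $L>0$, and
\[
\Phi_0(s)=\big(1+e^{-L(s-\delta/4)}\big)^{-1},\qquad\Phi=\Phi_0\big((x-c't)/T\big).
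\]
By \eqref{energy},
\[
\int\Phi\,\fs(u)\,dx\Big|_{t=T}\le\int\Phi\,\fs(u)\,dx\Big|_{t=1}+\int_1^T\!\!\int\Phi_x\big(\ff(u)-c'\fs(u)\big)\,dx\,dt .
\]
Insert \eqref{decouple} and let $T\to\infty$. The first term on the right tends to $\Phi_0(0)S(u(1))$. The $j$th soliton contributes $\Phi_0(c_j-c')S(\phi_{c_j})$ to the left side. To the double integral it contributes
\[
\int_0^1(c_j-c')\,\Phi_0'\big((c_j-c')s\big)\,ds\;S(\phi_{c_j})=\big(\Phi_0(c_j-c')-\Phi_0(0)\big)S(\phi_{c_j}).
\]
Both $\Phi$ and $\Phi_x$ are weights as in Lemma \ref{weights}, with $\nu=L/T$. So the contribution of $R_J$ to the double integral is at most $o(1)$. We conclude that
\[
\limsup_{T\to\infty}\int\Phi\,\fs(R_J)\,dx\Big|_{t=T}\le\Phi_0(0)S(u(1)).
\]
At $t=T$ we have $\Phi\ge\frac12$ for $x\ge(2k+\delta)T$. Also $\Phi_0(0)\to0$ as $L\to\infty$. By Lemma \ref{weights}, the first integral in \eqref{ext} tends to zero. For the second, use $c'=-k/4-\delta/2$ and $\Phi=\Phi_0((c't-x)/T)$.

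\smallskip
{\bf Step 4.} If $J_\infty<\infty$, take $J(t)=J_\infty$. Then (1), (2) and (3) follow from \eqref{sup}, \eqref{ext} and \eqref{decouple}.

If $J_\infty=\infty$, choose times $T_J\uparrow\infty$ such that the following hold for $t\ge T_J$. The norm $\|R_J(t)\|_{L^\infty}$ exceeds the right side of \eqref{sup} by at most $1/J$. The $L^1$ norm in \eqref{decouple} is at most $1/J$. The left side of \eqref{ext}, with $\delta=c_{J+1}-2k+1/J$, is at most $1/J$. Set $J(t)=J$ on $[T_J,T_{J+1})$. Since $c_J\to2k$, properties (1) and (2) follow. By \eqref{decouple}, $\sum_jS(\phi_{c_j})\le S(u(1))$, and (3) follows as well. This completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
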